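\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\eps{\varepsilon}
\newcommand{\fe}{\mathrm{e}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{The unitary Trotter formula with rough potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato proved in 1978 that the Trotter product formula for self-adjoint semigroups holds for every form sum. We show that its analogue for unitary groups is false, even for $-\Delta+V$ with $0\le V\in L^1(\R^3)$, and we find the integrability that it requires. For $d\ge3$, the formula holds for all $0\le V\in L^p(\R^d)$ if and only if $p\ge\min\{2,d/2\}$. Below this exponent, the Trotter products of a generic potential diverge at every nonzero time and on every nonzero state, and their subsequences approximate the dynamics of any bounded potential. For locally integrable potentials, and on tori, the threshold is $p=2$ in every dimension. We also show that the Zeno product formula can fail for a nonnegative Hamiltonian, and that it holds for a free particle observed in a bounded Lipschitz domain.
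\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the linear Schr\"odinger equation
\begin{equation}\label{model}
\left\{\begin{aligned}
&i\partial_tu(t,x)=-\Delta u(t,x)+V(x)u(t,x),\\
&u(0,x)=f(x),
\end{aligned}\right.
\end{equation}
on $\R^d$ or on $\T^d=(\R/2\pi\Z)^d$, with $f\in L^2$ and a rough real potential $V$. Put $H_0=-\Delta$. If $0\le V\in L^1_{\rm loc}$, or if $V$ is infinitesimally form bounded, then the form sum $H=H_0\dotplus V$ is self-adjoint and $u(t)=\fe^{-itH}f$. The \emph{Trotter products} of \eqref{model} are
\begin{equation}\label{trotter}
T_n^V(t)\triangleq\big(\fe^{-itH_0/n}\,\fe^{-itV/n}\big)^n,\qquad n\ge1 .
\end{equation}
They are the time slices of the Feynman path integral \cite{Nelson}, the split-step method of numerical analysis, and a basic algorithm of quantum simulation.

Trotter's theorem \cite{Trotter,Nelson} gives $T_n^V(t)\to\fe^{-itH}$ strongly when the operator sum $H_0+V$ is essentially self-adjoint. By Kato's inequality \cite{Kato72}, this covers $0\le V\in L^2_{\rm loc}$. For semigroups much more is true. Kato \cite{Kato78} proved that $(\fe^{-tA/n}\fe^{-tB/n})^n\to\fe^{-t(A\dotplus B)}$ strongly for all self-adjoint $A,B\ge0$ whose form sum is densely defined. It is a long-standing problem whether, under the same hypotheses,
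\begin{equation}\label{problem}
\big(\fe^{-itA/n}\fe^{-itB/n}\big)^n\longrightarrow\fe^{-it(A\dotplus B)}\quad\text{strongly};
\end{equation}
see \cite[Section 11.3]{JL} and \cite{ENZ}. The motivating case is $A=H_0$ and $B=V\in L^1_{\rm loc}$. The closest results that we know are of two kinds. Ichinose \cite{Ichinose} and Lapidus \cite{Lapidus} obtained convergence after modifying the factors, by spectral cutoffs and by resolvents respectively. For the unmodified product, \eqref{problem} holds in the sense of $L^2_{\rm loc}$ in the variable $t$; see Exner, Neidhardt and Zagrebnov \cite{ENZ} and the references there. This gives no information at a prescribed time.

On the numerical side, convergence rates are known for bounded potentials of low regularity \cite{BMW} and for Coulomb potentials \cite{Burgarth,FWS,FW}. In those works the domain of $H$ is $H^2$, so convergence itself is not in question.

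Related to our problem is the work of Mauser, Wu and Zhao \cite{MWZ} on the cubic Schr\"odinger equation on $\T$ with a rough potential $\xi$. They integrate by parts in time in the Duhamel formula. The boundary term
\begin{equation}\label{boundary}
\sum_{k_1+k_2=k,\ k^2\ne k_2^2}\frac{\hat\xi_{k_1}\hat f_{k_2}}{k^2-k_2^2}
\end{equation}
carries the singular part of the solution and determines its exact regularity. They prove sharpness on an arithmetic progression of frequencies along which $\fe^{itk^2}$ is constant. They also observe numerically that splitting fails for their roughest potentials, but they do not consider \eqref{problem}.

Here we answer \eqref{problem} in the negative and give the critical exponents for Schr\"odinger operators. On the torus we use, as they do, a progression of frequencies with prescribed phases.

\subsection{Convergence theory}

\begin{definition}[Convergence]
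The \emph{Trotter formula holds for $V$} if $T_n^V(t)f\to\fe^{-itH}f$ in $L^2$ for every $f\in L^2$, locally uniformly in $t\in\R$.
\end{definition}

\begin{theorem}[\textbf{Convergence for $L^p$-potential}]\label{thm:conv}
Let $p=1$ if $d=1$, let $1<p<\infty$ if $d=2$, and let $p=d/2$ if $d\ge3$. Then the Trotter formula holds for every real $V\in L^p(\R^d)+L^\infty(\R^d)$.
\end{theorem}

\begin{remark}
No sign condition is imposed. For $d\le3$ the potential may fail to be square integrable on every open set. In that case $D(H_0)\cap D(V)=\{0\}$, and Trotter's theorem does not apply.
\end{remark}

\subsection{Divergence theory}
Below the critical exponent, the products need not retain any information about $V$.

\begin{definition}[Universality]
The potential $V$ is \emph{universal at time $t$} if, for every real $W\in L^\infty$, some subsequence of $T_n^V(t)$ converges strongly to $\fe^{-it(H_0+W)}$.
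\end{definition}

If $V$ is universal at $t\ne0$, the choices $W=0$ and $W=\pi/t$ give the two cluster points $\pm\fe^{-itH_0}f$. So $T_n^V(t)f$ has no limit, not even a weak one, for any $f\ne0$. The word \emph{generic} will refer to a dense $G_\delta$ subset of the cone of nonnegative functions in the space considered.

\begin{theorem}[\textbf{Divergence for $L^p$-potential}]\label{thm:div}
Let $d\ge3$ and $1\le p<\min\{2,d/2\}$. A generic nonnegative $V\in L^p(\R^d)$ is universal at all times $t\ne0$ simultaneously.
\end{theorem}

\begin{remark}
Thus \eqref{problem} is false, and the $L^2_{\rm loc}$ convergence in \cite{ENZ} cannot be improved to convergence for almost every $t$, or even for one $t\neq0$. There is no conflict with \cite{ENZ}, because our subsequences depend on $t$. Theorems \ref{thm:conv} and \ref{thm:div}, with the classical result for $L^2_{\rm loc}$, show that for $d\ge3$ \emph{the Trotter formula holds for all $0\le V\in L^p(\R^d)$ if and only if $p\ge\min\{2,d/2\}$}.
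\end{remark}

Theorem \ref{thm:conv} uses the escape of high frequencies to infinity. When they can return, the classical exponent $2$ is sharp in every dimension.

\begin{theorem}[\textbf{Divergence for $L^p_{\rm loc}$-potential}]\label{thm:loc}
Let $d\ge1$, $1\le p<2$ and $t\ne0$. A generic nonnegative $V\in L^p_{\rm loc}(\R^d)$ is universal at time $t$.
\end{theorem}

\begin{theorem}[\textbf{Divergence on the torus}]\label{thm:torus}
Let $d\ge1$, $1\le p<2$ and $t/\pi\notin\mathbb Q$. A generic nonnegative $V\in L^p(\T^d)$ is universal at time $t$.
\end{theorem}

\subsection{Zeno counterpart}
Let $A\ge0$ be self-adjoint, and let $P$ be an orthogonal projection such that $A^{1/2}P$ is densely defined. Put $A_P=(A^{1/2}P)^*(A^{1/2}P)$. The formal choice $B=\infty\cdot(I-P)$ turns \eqref{problem} into the Zeno product formula
\begin{equation}\label{zeno}
\big(P\fe^{-itA/n}P\big)^n\longrightarrow\fe^{-itA_P}P\quad\text{strongly},
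\end{equation}
which describes a system under continual observation \cite{Friedman,MS}. Without semiboundedness such products can diverge \cite{Matolcsi}. For $A\ge0$, Exner and Ichinose \cite{EI05} proved \eqref{zeno} in the sense of $L^2_{\rm loc}$ in time.

\begin{theorem}[\textbf{Failure of the Zeno formula}]\label{thm:zeno-}
There are $A$ and $P$ as above, on a separable Hilbert space, such that $(P\fe^{-iA/n}P)^n$ has no strong limit.
\end{theorem}

\begin{remark}
The strong convergence \eqref{zeno} was asserted for all such pairs in \cite{EI21}. Theorem \ref{thm:zeno-} shows that, as a statement about every fixed time, this needs an additional hypothesis.
\end{remark}

The formula does hold in the basic physical example, as predicted in \cite{FPSS}.

\begin{theorem}[\textbf{Zeno formula for Lipschitz domains}]\label{thm:zeno+}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain, let $P=1_\Omega$, and let $H_\Omega$ be $-\Delta$ on $\Omega$ with Dirichlet conditions. Then $(P\fe^{-itH_0/n}P)^n\to\fe^{-itH_\Omega}P$ strongly, locally uniformly in $t\in\R$.
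\end{theorem}

We now describe the mechanism of divergence. For a time step $\tau$, our divisor is essentially $\frac2\tau\sin(\tau|k|^2/2)$, which resembles the one in \eqref{boundary}. We form the resulting corrector for a rapidly oscillating comb concentrated on a small set $E$. It is small in $L^2$, but it changes the generator by a prescribed potential outside $E$ and leaves a large defect on $E$. The new step is to choose $V$ afterwards, so that $\fe^{-i\tau V}$ acts on the corrected state as complex conjugation on $E$. Time reversal then cancels the defect. Every phase can be realized with $0\le V<2\pi/\tau$, so the cost in $L^p$ is only $\tau^{-1}|E|^{1/p}$.

The construction for Theorem \ref{thm:div} is related to the approximation of point interactions by resonant wells \cite{AHK}, to their homogenization \cite{FHT}, and to the oscillating test functions of \cite{CM}. The proof of Theorem \ref{thm:conv} uses Kato's factorization of the resolvent \cite{Kato66} and an off-diagonal gain in the spirit of Keel and Tao \cite{KT}.

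Section \ref{sec:pre} collects notation and two lemmas. Sections \ref{sec:conv} and \ref{sec:div} prove the convergence and divergence theorems. Section \ref{sec:zeno} treats the Zeno formula, and Section \ref{sec:con} records what remains open.

\section{Preliminaries}\label{sec:pre}

\subsection{Basic notations}
\begin{enumerate}
\item[(i)] $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$, and $\|\cdot\|_p$ is the $L^p$ norm. For functions, $o(\cdot)$ and $O(\cdot)$ refer to the $L^2$ norm as $\tau\to0$.
\item[(ii)] $X\lesssim Y$ means $X\le CY$ with $C$ independent of $\tau$.
\item[(iii)] A \emph{test function} is a real element of $C_c^\infty(\R^d)$ or $C^\infty(\T^d)$. For real $W\in L^\infty$, the complex span of the test functions is a core for $H_0+W$.
\item[(iv)] $\psi_r=r^{-d}\psi(\cdot/r)$. The \emph{phase} of $z\in\mathbb C$ is $z/|z|$, and is $1$ if $z=0$.
\end{enumerate}
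Complex conjugation exchanges $t$ and $-t$ in all our Schr\"odinger problems, so we only treat $t\ge0$.

\subsection{Some operators}
Write $U_s=\fe^{-isH_0}$. We use the dispersive bound $\|U_s\|_{L^1\to L^\infty}\le|s|^{-d/2}$ on $\R^d$, and the Galilean identity
\begin{equation}\label{galilei}
U_s(\fe^{ikx_1}h)(x)=\fe^{ikx_1-isk^2}(U_sh)(x-2sk\mathbf e_1),
\end{equation}
where $\mathbf e_1=(1,0,\dots,0)$, and $k\in\Z$ on the torus.

The centered version of the averaging operator of \cite{MWZ} is
\[
\mathcal D_\tau\triangleq\frac1\tau\int_{-\tau/2}^{\tau/2}U_s\,ds .
\]
It is a contraction and tends strongly to $I$. For real $v\in H^2$,
\begin{equation}\label{real}
\overline{U_{\tau/2}v}=U_{-\tau/2}v,\qquad
\im U_{\tau/2}v=-\sin(\tau H_0/2)v=-\frac\tau2\mathcal D_\tau H_0v .
\end{equation}

For $\lambda\ge1$, division by the discrete phase is the normal operator
\begin{equation}\label{G}
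G_\tau\triangleq\tau\big(\fe^{\tau(\lambda+iH_0)}-1\big)^{-1}=\tau\sum_{j\ge1}\fe^{-\lambda j\tau}U_{j\tau}.
\end{equation}
Its symbol gives $\tau+G_\tau+G_\tau^*=\tau^{-1}(\fe^{2\lambda\tau}-1)G_\tau^*G_\tau$. Hence
\begin{equation}\label{Gbound}
\|G_\tau\|\le\lambda^{-1},\qquad 2\lambda\,G_\tau^*G_\tau\le\tau+G_\tau+G_\tau^* .
\end{equation}

\subsection{Some tool lemmas}

\begin{lemma}\label{lem:chernoff}
Let $K$ be self-adjoint, let $S_\tau$ be contractions indexed by a sequence $\tau\to0$, and put $L_\tau=(I-S_\tau)/\tau$. Assume one of the following.
\begin{enumerate}
\item[(i)] $(\lambda+L_\tau)^{-1}\to(\lambda+iK)^{-1}$ weakly for some $\lambda>0$.
\item[(ii)] For each $f$ in a core of $K$ there are $v_\tau\to f$ with $L_\tau v_\tau\to iKf$.
\end{enumerate}
Then $S_\tau^n\to\fe^{-itK}$ strongly whenever $n\tau\to t\ge0$.
\end{lemma}

\begin{proof}
Put $R_\tau=(\lambda+L_\tau)^{-1}$ and $R=(\lambda+iK)^{-1}$. By the approximation theorem for discrete semigroups \cite[Chapter IX, Theorem 3.6]{KatoBook}, the conclusion holds if $R_\tau\to R$ strongly. In case (i), the accretivity of $L_\tau$ gives
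\[
\lambda\|R_\tau f\|^2\le\re\langle f,R_\tau f\rangle\to\re\langle f,Rf\rangle=\lambda\|Rf\|^2,
\]
so the weak convergence is strong. In case (ii), $R_\tau(\lambda+iK)f=v_\tau+o(1)\to f$. The vectors $(\lambda+iK)f$ are dense, and $\|R_\tau\|\le1/\lambda$.
\end{proof}

\begin{lemma}[Locality of one step]\label{lem:local}
Let $0<\eps<\frac12$ and $r=\tau^{\frac12-\eps}$. There is $k_0=k_0(d,\eps)$ such that the differential operator $\mathcal T_s=\sum_{k<k_0}(-isH_0)^k/k!$ has the following property. If $\|H_0^kg_\tau\|\le C_kr^{-2k-d}$ for every $k\ge0$, then
\[
\sup_{|s|\le\tau}\|U_sg_\tau-\mathcal T_sg_\tau\|\lesssim\tau^2 .
\]
In particular, $U_sg_\tau=O(\tau^2)$ outside $\supp g_\tau$.
\end{lemma}

\begin{proof}
By Taylor's formula, the difference is at most $\tau^{k_0}\|H_0^{k_0}g_\tau\|\lesssim\tau^{2k_0\eps-d/2}$.
\end{proof}

\section{Proof for convergence theory}\label{sec:conv}

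Let $d$ and $p$ be as in Theorem \ref{thm:conv}. The symbol of $G_\tau$ does not decay, because of the resonances $\tau|k|^2\in2\pi\Z$. The next lemma shows that they are harmless for small potentials. It is essential that the sum \eqref{G} has no term with $j=0$.

\begin{lemma}\label{lem:BS}
Let $b\ge0$ satisfy $b^2\le2/\tau$ and $\|b^2\|_p\le\delta\le1$. Then $\|bG_\tau b\|\le C\delta^{1/2}$ for all $\lambda\ge1$, where $C$ depends only on $d$ and $p$.
\end{lemma}

\begin{proof}
$\bullet$ \textbf{Case 1: $d\le2$.} Interpolation and H\"older's inequality give $\|bU_sb\|\le\delta s^{-d/(2p)}$ for $s>0$. Since $d<2p$,
\[
\|bG_\tau b\|\le\delta\int_0^\infty\fe^{-s}s^{-d/(2p)}\,ds\lesssim\delta .
\]

$\bullet$ \textbf{Case 2: $d\ge3$.} For $k\in\Z$, let $b_k$ be the restriction of $b$ to $\{2^k\le b^2<2^{k+1}\}$. Only indices with $2^k\le2/\tau$ occur. We have $\|b_k\|_\infty^2\lesssim2^k$ and $\|b_k\|_2^2\lesssim\delta^{d/2}2^{k(1-d/2)}$. With $\mu=2^{(k+l)/2}$, unitarity and the dispersive bound give
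\begin{equation}\label{block}
\|b_kU_sb_l\|\lesssim\mu\min\big\{1,(\mu|s|/\delta)^{-d/2}\big\}.
\end{equation}
The right side is nonincreasing in $|s|$, so comparison with its integral yields
\begin{equation}\label{diag}
\|b_kG_\tau b_l\|\le\tau\sum_{j\ge1}\|b_kU_{j\tau}b_l\|\lesssim\delta .
\end{equation}

We also need decay in $|k-l|$. Let $k\ge l$; the other case follows in the same way for the adjoint. Put $s_0=2^{-l-(k-l)/4}$. Write $G_\tau=G'+G''$, where $G'$ contains the terms of \eqref{G} with $j\tau\le s_0$. By \eqref{block},
\[
\|b_kG''b_l\|\lesssim(\mu s_0)^{1-d/2}\le2^{-(k-l)/8}.
\]
The sum $G'$ has at most $s_0/\tau$ terms. Hence, by \eqref{diag},
\[
\|b_kG'\|^2=\|b_kG'G'^*b_k\|\le s_0\,\tau\sum_{j\in\Z}\|b_kU_{j\tau}b_k\|\lesssim s_0(\tau2^k+\delta)\lesssim s_0 .
\]
Thus $\|b_kG'b_l\|\lesssim(s_02^l)^{1/2}=2^{-(k-l)/8}$. Taking the geometric mean with \eqref{diag}, we get
\[
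\|b_kG_\tau b_l\|\lesssim\delta^{1/2}2^{-|k-l|/16}.
\]
The $b_k$ live on disjoint sets, so Schur's test completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conv}}
Put $\xi_\tau=(\fe^{-i\tau V}-1)/\tau$, and factor it as $\xi_\tau=a_\tau b_\tau$ with $a_\tau=|b_\tau|=|\xi_\tau|^{1/2}$. Then $a_\tau^2\le\min\{|V|,2/\tau\}$. Pointwise,
\[
a_\tau\to a\triangleq|V|^{1/2},\qquad b_\tau\to b\triangleq-i\operatorname{sgn}(V)|V|^{1/2}.
\]

$\bullet$ \textbf{Uniform bounds.} Let $a_\tau'=a_\tau1_{\{|V|>\Lambda\}}$. By Lemma \ref{lem:BS}, we can fix $\Lambda$ so that $\|a_\tau'G_\tau a_\tau'\|\le\frac14$ for all $\tau$ and all $\lambda\ge1$. Then \eqref{Gbound} gives $\|G_\tau a_\tau'\|^2=\|G_\tau^*a_\tau'\|^2\le2/\lambda$. Since $|a_\tau-a_\tau'|\le\Lambda^{1/2}$, the operator $Q_\tau=b_\tau G_\tau a_\tau$ satisfies
\[
\|Q_\tau\|\le\tfrac14+2(2\Lambda/\lambda)^{1/2}+\Lambda/\lambda\le\tfrac12
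\]
for a large $\lambda$, which we now fix. The operators $b_\tau G_\tau$ and $a_\tau G_\tau^*$ are also uniformly bounded.

$\bullet$ \textbf{Strong limits.} Let $G=(\lambda+iH_0)^{-1}$ and $Q=bGa$. The operator $Q$ is bounded, because multiplication by $a$ maps $H^1$ to $L^2$. The symbol of $G_\tau$ converges boundedly to that of $G$. So for Schwartz $f$ we have $G_\tau f\to Gf$ in $L^2\cap L^\infty$. As $|b_\tau|\le a\in L^2+L^\infty$, dominated convergence gives $b_\tau G_\tau f\to bGf$. By the uniform bounds, $b_\tau G_\tau\to bG$ strongly. Likewise $a_\tau G_\tau^*\to aG^*$ strongly.

If $g\in L^2$ vanishes outside a set on which $V$ is bounded, then $a_\tau g\to ag$, and hence $Q_\tau g\to Qg$. Such $g$ are dense. Therefore $Q_\tau\to Q$ strongly, $\|Q\|\le\frac12$, and $(I-Q_\tau)^{-1}\to(I-Q)^{-1}$ strongly.

$\bullet$ \textbf{The resolvents.} Put $L_\tau=(I-U_\tau\fe^{-i\tau V})/\tau$ and $\lambda_\tau=(\fe^{\lambda\tau}-1)/\tau$. Then $G_\tau^{-1}-\xi_\tau=U_{-\tau}(\lambda_\tau+L_\tau)$. So for $f\in L^2$ the vector
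\[
u_\tau\triangleq(\lambda_\tau+L_\tau)^{-1}U_\tau f=(\lambda+L_\tau)^{-1}f+o(1)
\]
solves $u_\tau=G_\tau f+G_\tau a_\tau b_\tau u_\tau$. Multiply by $b_\tau$ and solve for $b_\tau u_\tau$. For $g\in L^2$ this gives
\[
\langle u_\tau,g\rangle=\langle G_\tau f,g\rangle+\big\langle(I-Q_\tau)^{-1}b_\tau G_\tau f,\,a_\tau G_\tau^*g\big\rangle .
\]
By the definition of the form sum, $u=(\lambda+iH)^{-1}f\in H^1$ solves $u=Gf+Gabu$. It therefore satisfies the same identity without the subscripts $\tau$. Hence $u_\tau\to u$ weakly, and Lemma \ref{lem:chernoff}(i) applies along every sequence $\tau\to0$. Taking $\tau=t_n/n$ with $t_n\to t$ gives the locally uniform convergence. \qed

\section{Proof for divergence theory}\label{sec:div}

We first reduce the three theorems to the construction of a corrector. Fix test functions $V_0\ge0$ and $W$, and put $\xi=W-V_0$.

\begin{lemma}[Time reversal]\label{lem:mirror}
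Along a sequence $\tau\to0$, let $E=E_\tau$ be measurable sets with $1_E\to0$ strongly on $L^2$, and let $m=m_\tau$ be measurable functions of modulus one on $E$. Suppose that for each test function $f$ there are real $v=v_\tau\in H^2$ such that $v\to f$ in $L^2$ and $w=U_{\tau/2}v$ satisfies
\begin{align}
\Big\|\im w+\frac\tau2(H_0+\xi)f\Big\|_{L^2(E^c)}&=o(\tau),\label{outside}\\
\|\im(\overline m\,w)\|_{L^2(E)}&=o(\tau).\label{inside}
\end{align}
Define $V_\tau=V_0$ on $E^c$, and define $V_\tau\in[0,2\pi/\tau)$ on $E$ by $\fe^{-i\tau V_\tau}=\overline m^{\,2}$. Then, with $\sigma=\tau$,
\begin{equation}\label{wrong}
\big(U_\sigma\fe^{-i\sigma V_\tau}\big)^n\to\fe^{-it(H_0+W)}\quad\text{strongly whenever }n\sigma\to t .
\end{equation}
If in addition
\begin{equation}\label{robust}
\tau\|H_0v\|\to0\quad\text{for each }f,
\end{equation}
then \eqref{wrong} holds for any $\sigma=\tau+O(\tau^2)$.
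\end{lemma}

\begin{proof}
On $E$, \eqref{inside} gives $\fe^{-i\tau V_\tau}w-\overline w=2i\,\overline m\im(\overline mw)=o(\tau)$. On $E^c$, \eqref{outside} and $w\to f$ give
\[
\fe^{-i\tau V_\tau}w-\overline w=2i\im w+(\fe^{-i\tau V_0}-1)w=-i\tau(H_0+W)f+o(\tau).
\]
Since $1_E(H_0+W)f\to0$, we obtain on the whole space
\begin{equation}\label{conj}
\fe^{-i\tau V_\tau}w=\overline w-i\tau(H_0+W)f+o(\tau).
\end{equation}
By \eqref{real}, $U_{\tau/2}\overline w=v$. So for $\sigma=\tau$ the unitary operator $S=U_{\sigma/2}\fe^{-i\sigma V_\tau}U_{\sigma/2}$ satisfies
\begin{equation}\label{step}
Sv=v-i\sigma(H_0+W)f+o(\sigma).
\end{equation}
This extends linearly to the complex span of the test functions. Now \eqref{wrong} follows from Lemma \ref{lem:chernoff}(ii), because $(U_\sigma\fe^{-i\sigma V_\tau})^n=U_{\sigma/2}S^nU_{-\sigma/2}$.

Next let $\sigma=\tau+O(\tau^2)$. By \eqref{robust}, $U_{\sigma/2}v=w+o(\tau)$. Moreover,
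\[
\|(\fe^{-i\sigma V_\tau}-\fe^{-i\tau V_\tau})w\|\lesssim\tau^2\|V_\tau w\|\lesssim\tau\|1_Ew\|+\tau^2=o(\tau).
\]
Thus \eqref{conj} remains true with $\fe^{-i\sigma V_\tau}$ and $U_{\sigma/2}v$ in place of $\fe^{-i\tau V_\tau}$ and $w$. This gives \eqref{step} again.
\end{proof}

Note that $E$ and $m$ must not depend on $f$. Let $\mathcal X$ be the cone of nonnegative functions in $L^p(\R^d)$, $L^p_{\rm loc}(\R^d)$ or $L^p(\T^d)$. It is completely metrizable, and the nonnegative test functions are dense in it.

\begin{lemma}[Category argument]\label{lem:baire}
Suppose that for all $V_0$ and $W$ the hypotheses of Lemma \ref{lem:mirror} can be met with $V_\tau\to V_0$ in $\mathcal X$.
\begin{enumerate}
\item[(i)] If this holds along $\tau=t/n$, then a generic $V\in\mathcal X$ is universal at $t$.
\item[(ii)] If it holds for all small $\tau$, together with \eqref{robust}, then a generic $V\in\mathcal X$ is universal at all $t>0$.
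\end{enumerate}
\end{lemma}

\begin{proof}
Let $\{f_l\}$ be dense in $L^2$, and let $\{W_k\}$ be test functions that are dense in real $L^2_{\rm loc}$. For $\nu\in\N$, put $I_\nu=\{t\}$ in case (i) and $I_\nu=[1/\nu,\nu]$ in case (ii). Let $\mathcal G_{k,\nu}$ be the set of $V\in\mathcal X$ such that, for some $\tau<1/\nu$,
\[
\sup_{s\in I_\nu}\max_{l\le\nu}\big\|T^V_{\lceil s/\tau\rceil}(s)f_l-\fe^{-is(H_0+W_k)}f_l\big\|<\frac1\nu .
\]
By dominated convergence, $(s,V)\mapsto T_n^V(s)f_l$ is continuous. For fixed $\tau$ only finitely many $n$ occur, and $I_\nu$ is compact. So $\mathcal G_{k,\nu}$ is open.

To prove density, take $W=W_k$ and any $V_0$. For $s\in I_\nu$, put $n=\lceil s/\tau\rceil$ and $\sigma=s/n$. Then $\sigma=\tau$ in case (i), and $0\le\tau-\sigma\le\nu\tau^2$ in case (ii). Apply \eqref{wrong} along arbitrary sequences $\tau\to0$ and convergent sequences $s\in I_\nu$. It shows that the supremum above tends to $0$ for $V=V_\tau$. Hence $V_\tau\in\mathcal G_{k,\nu}$ for small $\tau$, and $\mathcal G_{k,\nu}$ is dense.

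By Baire's theorem, $\bigcap_{k,\nu}\mathcal G_{k,\nu}$ is a dense $G_\delta$. Let $V$ belong to it, and let $W\in L^\infty$ be real. Choose $W_{k(\nu)}\to W$ in $L^2_{\rm loc}$. Then $H_0+W_{k(\nu)}\to H_0+W$ on a common core, so the unitary groups converge strongly. Let $\tau_\nu$ be a step given by $V\in\mathcal G_{k(\nu),\nu}$. Then $T^V_{\lceil s/\tau_\nu\rceil}(s)\to\fe^{-is(H_0+W)}$ strongly for every $s\in\bigcup_\nu I_\nu$.
\end{proof}

In the three constructions below, $f$ is a test function and $h=\xi f$.

\subsection{Proof of Theorem \ref{thm:div}}
Fix $q$ with $p<q<\min\{2,d/2\}$, and then $\eps>0$ with
\begin{equation}\label{q}
1+2\eps<q<\min\{2-4\eps,\ d(\tfrac12-\eps)\}.
\end{equation}
Put $r=\tau^{\frac12-\eps}$ and $\ell=r\tau^{-q/d}$. Then $\ell\to0$ and $(r/\ell)^d=\tau^q$. Define
\[
E=\bigcup_{y\in\ell\Z^d\cap\,\supp\xi}B(y,r),\qquad\text{so that}\quad|E|\lesssim\tau^q .
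\]
Whatever $m$ is, we have $\|V_\tau-V_0\|_p\lesssim\tau^{q/p-1}\to0$. By Lemma \ref{lem:baire}(ii), it remains to construct $v$ and $m$.

$\bullet$ \textbf{The corrector.} Let $\Gamma$ be the real $\Z^d$-periodic Green function, with $-\Delta\Gamma=\sum_{j\in\Z^d}\delta_j-1$. Near each lattice point it differs from the Newtonian kernel by a smooth function. Take a test function $\psi$ supported in $B(0,1)$ with $\int\psi=1$, and put
\[
\chi=-\ell^2\Gamma(\cdot/\ell)*\psi_r,\qquad\rho=\ell^d\sum_{y\in\ell\Z^d}\psi_r(\cdot-y).
\]
Then $H_0\chi=1-\rho$, and
\begin{equation}\label{chi}
|\partial^\gamma\chi(x)|\lesssim\ell^d\big(r+\operatorname{dist}(x,\ell\Z^d)\big)^{2-d-|\gamma|}.
\end{equation}
To see \eqref{chi}, differentiate $\Gamma$ when the distance exceeds $2r$, and $\psi_r$ otherwise.

Choose a test function $\eta\ge0$ with $\sum_{j\in\Z^d}\eta(\cdot-j)=1$ and $\eta=1$ on $B(0,\frac14)$. Put
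\[
h_\flat(x)=\sum_{y\in\ell\Z^d}h(y)\,\eta\Big(\frac{x-y}\ell\Big),\qquad v=f+h_\flat\chi .
\]
The function $h_\flat$ is supported in a fixed ball and equals $h(y)$ on $B(y,\ell/4)$ for $y\in\ell\Z^d$. It satisfies $|h_\flat-h|\lesssim\ell$, and $|\partial^\gamma h_\flat|\lesssim\ell^{1-|\gamma|}$ for $|\gamma|\ge1$. By \eqref{chi} and \eqref{q},
\[
\|v-f\|^2\lesssim\ell^{d}\int_{|x|\le\sqrt d\,\ell}(r+|x|)^{4-2d}\,dx\lesssim\ell^4+r^4\tau^{-q}|\log\tau|\to0 .
\]
Both $h_\flat\chi$ and $h_\flat\rho$ satisfy the hypothesis of Lemma \ref{lem:local}.

$\bullet$ \textbf{Estimate outside $E$.} We have $H_0v=g-h_\flat\rho$, where
\[
g=H_0f+h_\flat-2\nabla h_\flat\cdot\nabla\chi-\chi\Delta h_\flat .
\]
On the support of $\nabla h_\flat$, \eqref{chi} gives $|\chi|\lesssim\ell^2$ and $|\nabla\chi|\lesssim\ell$. Hence $g=(H_0+\xi)f+O(\ell)$. Also $\|h_\flat\rho\|\lesssim\tau^{-q/2}$, which proves \eqref{robust} because $q<2$. By \eqref{real},
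\[
\im w=-\frac\tau2\mathcal D_\tau g+\frac\tau2\mathcal D_\tau(h_\flat\rho).
\]
Here $\mathcal D_\tau g\to(H_0+\xi)f$. Since $h_\flat\rho$ is supported in $E$, Lemma \ref{lem:local} shows that the last term is $O(\tau^3)$ on $E^c$. This proves \eqref{outside}.

$\bullet$ \textbf{Estimate on $E$.} By Lemma \ref{lem:local},
\[
w=U_{\tau/2}f+\mathcal T_{\tau/2}(h_\flat\chi)+O(\tau^2).
\]
Put $\zeta=\mathcal T_{\tau/2}\chi$. On a ball $B(y,r)$ of $E$, the function $h_\flat$ is constant, so $\mathcal T_{\tau/2}(h_\flat\chi)=f(y)\xi(y)\zeta$. On the same ball $|U_{\tau/2}f-f(y)|\lesssim r$ pointwise. Let $m$ be the phase of $1+\xi(y)\zeta$ there. It does not depend on $f$, and $\overline m\,f(y)(1+\xi(y)\zeta)$ is real. Hence, by \eqref{q},
\[
\|\im(\overline mw)\|_{L^2(E)}\lesssim r|E|^{1/2}+\tau^2\lesssim\tau^{\frac{1+q}2-\eps}=o(\tau).
\]
This is \eqref{inside}. \qed

\subsection{Proof of Theorem \ref{thm:loc}}
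This proof and the next use the same comb, with $D=1$ and $D=5$ respectively. Fix $0<\eps<1$ with $q\triangleq(2-\eps)(1-\eps)>p$, and define $N$ by $N^D=\tau^{\eps-2}$. Take an even test function $\beta$ supported in the unit ball of $\R^D$, with $\beta(0)=1$. Put
\[
\rho(y)=\sum_{j\in\Z^D}\beta(j/N)\fe^{ij\cdot y},\qquad F=\{y\in\T^D:|y|\le N^{\eps-1}\}.
\]
The function $\rho$ is real. By Poisson summation,
\begin{equation}\label{comb}
\sup_{y\notin F}|\rho(y)|\to0,\qquad|F|\lesssim\tau^q .
\end{equation}

Now let $D=1$ and $M=\tau^{-2}$, and fix a ball $B_0\supset\supp\xi$. Define
\[
E_0=\{x\in B_0:Mx_1\in F\},\qquad B_j=B_0+2\tau jM\mathbf e_1,\qquad E=E_0\cup\bigcup_{0<|j|\le N}B_j .
\]
Then $|E_0|\lesssim\tau^q$. For small $\tau$ the balls $B_j$ are disjoint, and those with $j\ne0$ leave every compact set as $\tau\to0$. Hence $1_E\to0$ strongly, and $V_\tau\to V_0$ in $L^p_{\rm loc}$ for any choice of $m$.

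Put
\[
g=\big(1-\rho(Mx_1)\big)h,\qquad v=f+\tau\sin(\tau H_0/2)g .
\]
The function $v$ is real, and $\|v-f\|\le\tau\|g\|\lesssim\tau N^{1/2}=\tau^{\eps/2}$. Moreover,
\[
w=U_{\tau/2}f-\frac{i\tau}2(g-U_\tau g).
\]
We compute $U_\tau g$ by \eqref{galilei} and replace $U_\tau h$ by $h$. The result is
\[
g^\sharp=-\sum_{0<|j|\le N}\beta(j/N)\,\fe^{ijMx_1-i\tau j^2M^2}h(x-2\tau jM\mathbf e_1).
\]
Since $|U_\tau h-h|\lesssim\tau(1+|x|)^{-d-1}$, we have $\|U_\tau g-g^\sharp\|_\infty\lesssim\tau$ and $\|U_\tau g-g^\sharp\|_1\lesssim\tau N$. So $\|U_\tau g-g^\sharp\|\lesssim\tau N^{1/2}\to0$, and
\begin{equation}\label{wloc}
w=f-\frac{i\tau}2\big(H_0f+g-g^\sharp\big)+o(\tau).
\end{equation}
On $E^c$ we have $g^\sharp=0$, and $g=h+o(1)$ by \eqref{comb}. This gives \eqref{outside}.

On $E_0$, let $m$ be the phase of $1-\frac{i\tau}2\xi\,(1-\rho(Mx_1))$. On $B_j$ with $j\ne0$, let $m=i\fe^{ijMx_1-i\tau j^2M^2}$. For small $\tau$, the function $f$ vanishes on these $B_j$. Then \eqref{wloc} gives
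\[
\|\im(\overline mw)\|_{L^2(E)}\le\tau\|1_EH_0f\|+o(\tau)=o(\tau).
\]
Lemma \ref{lem:baire}(i) completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:torus}}
Let $\tau=t/n$, so that $\tau/\pi$ is irrational. We use the comb above with $D=5$. We shall place the corrector on a progression $\{j\cdot M:j\in\Z^5,\ |j|\le N\}$ of frequencies in $x_1$, along which $U_{\tau/2}$ imitates the free evolution on $\T^5$.

$\bullet$ \textbf{Choice of the progression.} Weyl's theorem \cite{Weyl} states that a real polynomial in several integer variables is equidistributed modulo $1$ over growing cubes if one of its nonconstant coefficients is irrational. Consider the twenty quantities $\tau M_i$, $\tau M_i^2/2$ and $\tau M_iM_l$, where $M\in\N^5$ and $i<l$. The theorem applies to each of their nontrivial integer combinations, divided by $2\pi$. So they are jointly equidistributed modulo $2\pi$. Consequently, a set of $M$ of positive density satisfies
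\begin{equation}\label{weyl}
\tau M_i\equiv0,\qquad\tau M_i^2/2\equiv N^{-2},\qquad\tau M_iM_l\equiv0\quad(i<l)\pmod{2\pi},
\end{equation}
with errors at most $\tau^{10}$.

Choose a trigonometric polynomial $\Phi\ge1_F$ on $\T^5$ with $\int\Phi\le2|F|$. Finitely many hyperplanes have density zero. So we can also require $j\cdot M\ne0$ for every $j\ne0$ that has $|j|\le2N$ or lies in the spectrum of $\Phi$. Fix such an $M$ and put
\[
E=\{x\in\T^d:x_1M\in F\}.
\]
Then $|E|\le\int_{\T^d}\Phi(x_1M)\,dx\lesssim\tau^q$. Hence $V_\tau\to V_0$ in $L^p$ for any choice of $m$.

$\bullet$ \textbf{The corrector.} For $0<|j|\le N$ put
\[
c_j=-\frac\tau2\,\frac{\beta(j/N)}{\sin(|j|^2/N^2)},
\]
and define
\[
\chi(x)=\sum_jc_j\fe^{i(j\cdot M)x_1},\qquad\zeta(x)=\sum_jc_j\fe^{-i|j|^2/N^2}\fe^{i(j\cdot M)x_1}.
\]
The $c_j$ are real and even in $j$. So $\chi$ is real, and $\im\zeta=-\frac\tau2(1-\rho(x_1M))$. The frequencies $j\cdot M$ are distinct, and therefore
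\[
\|\chi\|^2=\|\zeta\|^2\lesssim\tau^2N^4\sum_{0<|j|\le N}|j|^{-4}\lesssim\tau^2N^5=\tau^\eps .
\]
Thus $v=f+h\chi$ tends to $f$. By \eqref{galilei} and \eqref{weyl},
\[
\|U_{\tau/2}(h\chi)-(U_{\tau/2}h)\zeta\|\lesssim N^2\tau^{10}\sum_j|c_j|\lesssim\tau^2 .
\]
Also $\|(U_{\tau/2}h-h)\zeta\|\lesssim\tau\|\zeta\|=o(\tau)$. It follows that
\[
w=(1+\xi\zeta)f-\frac{i\tau}2H_0f+o(\tau).
\]
The formula for $\im\zeta$ and \eqref{comb} give \eqref{outside}. If $m$ is the phase of $1+\xi\zeta$, then \eqref{inside} follows from $1_EH_0f\to0$. We conclude by Lemma \ref{lem:baire}(i). \qed

\section{Proof for the Zeno counterpart}\label{sec:zeno}

\subsection{Proof of Theorem \ref{thm:zeno-}}
As in Section \ref{sec:div}, we use that one step cannot distinguish an energy just below $2\pi/\tau$ from a negative energy. Let $\mathcal K$ be a Hilbert space with orthonormal basis $e_0,e_1,\dots$.

$\bullet$ \textbf{Parameters.} Put $n_0=1$. For $j=1,2,\dots$ make the following choices in order.
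\begin{enumerate}
\item[(i)] Choose $0<\eps_j\le2^{-j}$ with $\eps_j^{-2}\in\pi n_{j-1}\N$.
\item[(ii)] Choose $\Lambda_j\in2\pi n_{j-1}\N$ so large that $\alpha_j=\Lambda_j^{-1/2}(\eps_je_0+\eps_j^{-1}e_j)$ has norm at most $2^{-j}$.
\item[(iii)] Let $C_j$ be the largest of $2\eps_j^{-2}$, $\Lambda_1,\dots,\Lambda_j$ and $\Lambda_1',\dots,\Lambda_{j-1}'$. Choose a multiple $n_j\ge6C_j^2$ of $n_{j-1}$, and put $\Lambda_j'=2\pi n_j-2\eps_j^{-2}>0$.
\end{enumerate}

$\bullet$ \textbf{The operators.} Define $Z:\mathcal K\to\ell^2\oplus\ell^2$ by
\[
Zx=\Big((\langle x,\alpha_j\rangle)_{j\ge1},\ (2^{-1/2}\langle x,e_j\rangle)_{j\ge1}\Big).
\]
It is a contraction. So $Jx=(Zx,(I-Z^*Z)^{1/2}x)$ is an isometry of $\mathcal K$ into $\ell^2\oplus\ell^2\oplus\mathcal K$. On this space put
\[
P=JJ^*,\qquad A=\operatorname{diag}(\Lambda_j)\oplus\operatorname{diag}(\Lambda_j')\oplus0\ge0 .
\]
We have $\|A^{1/2}Je_0\|^2=\sum_j\eps_j^2\le\frac13$, and $Je_j\in D(A)$ for $j\ge1$. Hence $A^{1/2}P$ is densely defined.

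Obtain $A_j$ from $A$ by replacing $\Lambda_j'$ with $-2\eps_j^{-2}$, and all $\Lambda_i,\Lambda_i'$ for $i>j$ with $0$. Each eigenvalue changes by a multiple of $2\pi n_j$, so $\fe^{-iA/n_j}=\fe^{-iA_j/n_j}$. Put $K_j=J^*A_jJ$. Since $\|A_j\|\le C_j$, Taylor's formula and telescoping give
\begin{equation}\label{alias}
\big\|(J^*\fe^{-iA/n_j}J)^{n_j}-\fe^{-iK_j}\big\|\le C_j^2/n_j\le\tfrac16 .
\end{equation}

$\bullet$ \textbf{Escape of mass.} Write $x_i=\langle x,e_i\rangle$. The two eigenvalues of index $j$ contribute
\[
|\eps_jx_0+\eps_j^{-1}x_j|^2-\eps_j^{-2}|x_j|^2=\eps_j^2|x_0|^2+2\re(x_0\overline{x_j})
\]
to $\langle K_jx,x\rangle$. Therefore $K_jx=K_j'x+x_0e_j+x_je_0$, where
\[
K_j'\ge0,\qquad K_j'e_j=0,\qquad\langle K_j'e_0,e_0\rangle\le\tfrac13 .
\]
By the spectral theorem, $\kappa(s)=\langle\fe^{-isK_j'}e_0,e_0\rangle$ satisfies $|\kappa(s)-1|\le s/3$ for $s\ge0$. For $x(s)=\fe^{-isK_j}e_0$, Duhamel's formula gives
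\[
x_j(s)=-i\int_0^sx_0(s')\,ds',\qquad x_0(s)=\kappa(s)-i\int_0^s\kappa(s-s')x_j(s')\,ds' .
\]
The first identity gives $|x_j(s)|\le s$. The second then gives $|x_0(s)-1|\le s/3+s^2/2$. Returning to the first, we find $|x_j(1)|\ge\frac23$. By \eqref{alias},
\[
\big|\big\langle(P\fe^{-iA/n_j}P)^{n_j}Je_0,\,Je_j\big\rangle\big|\ge\tfrac12\qquad\text{for all }j\ge1 .
\]
Since $n_j\to\infty$ and $Je_j\to0$ weakly, $(P\fe^{-iA/n}P)^nJe_0$ has no limit in norm. \qed

\subsection{Proof of Theorem \ref{thm:zeno+}}
We extend functions on $\Omega$ by zero. Put $F_\tau=(I-U_\tau)/\tau$. For $f\in L^2(\Omega)$, let $u_\tau\in L^2(\Omega)$ solve $u_\tau+PF_\tau u_\tau=f$. Since $\re\langle F_\tau u,u\rangle=\frac\tau2\|F_\tau u\|^2$, pairing the equation with $u_\tau$ gives
\begin{equation}\label{dissip}
\|u_\tau\|\le\|f\|,\qquad\|F_\tau u_\tau\|\lesssim\tau^{-1/2}.
\end{equation}
By Lemma \ref{lem:chernoff}(i) on $L^2(\Omega)$, it suffices to prove
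\begin{equation}\label{goal}
\langle u_\tau,(1-iH_\Omega)\phi\rangle\to\langle f,\phi\rangle\qquad\text{for all }\phi\in D(H_\Omega).
\end{equation}

On a bounded Lipschitz domain, $D(H_\Omega)\subset H^{3/2}(\Omega)$ \cite{JK}. Extension by zero maps $H^{1/4}(\Omega)$ into $H^{1/4}(\R^d)$. Applying this to $\nabla\phi$, we see that $\phi\in H^{5/4}(\R^d)$. Moreover,
\[
H_0\phi=H_\Omega\phi+\mu,\qquad\mu\in H^{-1}(\R^d),\qquad\supp\mu\subset\partial\Omega\cap\supp\phi .
\]
Multiplication by test functions preserves $D(H_\Omega)$. After a partition of unity, we may therefore assume that there is an open truncated cone $\mathcal C$ with vertex $0$ such that $\supp\mu+\mathcal C$ does not meet $\Omega$.

Choose a test function $\psi$ supported in $\mathcal C$ with $\int\psi=1$ and $\int x\psi=0$. Let $r=\tau^{9/20}$. Plancherel's identity gives $\|\phi-\phi*\psi_r\|\lesssim r^{5/4}=o(\tau^{1/2})$. Hence, by \eqref{dissip},
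\[
\langle f-u_\tau,\phi\rangle=\langle F_\tau u_\tau,\phi\rangle=\big\langle u_\tau,PF_\tau^*(\phi*\psi_r)\big\rangle+o(1).
\]
Finally,
\[
PF_\tau^*(\phi*\psi_r)=-\frac i\tau\int_0^\tau PU_{-s}\big((H_\Omega\phi)*\psi_r+\mu*\psi_r\big)\,ds .
\]
The first term tends to $-iH_\Omega\phi$ in $L^2$. The function $\mu*\psi_r$ vanishes on $\Omega$, and $\|H_0^k(\mu*\psi_r)\|\lesssim r^{-2k-1}$. So the second term is $O(\tau^2)$ by Lemma \ref{lem:local}. This proves \eqref{goal}. \qed

\section{Conclusion}\label{sec:con}
Kato's product formula for form sums does not extend to unitary groups. For nonnegative potentials, the critical exponent is $\min\{2,d/2\}$ in $L^p(\R^d)$ with $d\ge3$, and it is $2$ in $L^p_{\rm loc}(\R^d)$ and in $L^p(\T^d)$. The Zeno formula also fails in general, but holds for a free particle in a bounded Lipschitz domain. We have not decided the endpoint case $0\le V\in L^1(\R^2)$, and Theorem \ref{thm:torus} says nothing about times that are rational multiples of $\pi$.

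\end{document}
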